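\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{constr}[subsection]{Construction}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}

\title{Quotients of Cremona groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be any field and let $n\ge 3$. We show that the Cremona group $\Cr_n(k)$ is neither simple nor perfect; that it maps onto the free product of $\Z/2$ with an infinite direct sum of copies of $\Z/2$, and so is SQ-universal; and that it is not generated by linear and Jonqui\`eres transformations. In particular, the Cremona group of $\PP^3$ over an algebraically closed field of characteristic $p$ is not simple, for every prime $p$. The proofs use neither resolution of singularities, nor the minimal model program, nor boundedness of Fano varieties.
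\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper $k$ is a field of any characteristic and $n\ge 3$ is an integer. The Cremona group $\Cr_n(k)$ is the group of birational transformations of $\PP^n_k$. We identify it with the group of $k$-automorphisms of $k(x_1,\dots,x_n)$.

The question whether Cremona groups are simple goes back to Enriques. For the plane the answer is negative, by Cantat--Lamy \cite{CL} over algebraically closed fields and by Lonjou \cite{Lonjou} over all fields. For $n\ge 3$ and $k\subseteq\mathbb C$, Blanc--Lamy--Zimmermann \cite{BLZ} constructed homomorphisms from $\Cr_n(k)$ onto $\Z/2$ by counting Sarkisov links between conic bundles. Their proof rests on the Sarkisov program and its relations \cite{HM,Kaloghiros} and on Birkar's boundedness of Fano varieties \cite{BAB}. Many more quotients of $\Cr_n(\mathbb C)$ for $n\ge 4$ were found by Blanc--Schneider--Yasinsky \cite{BSY}.

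The theorems on which these arguments rely are theorems in characteristic zero. A different source of homomorphisms, which also works in characteristic $p$, is the motivic invariant of Lin--Shinder \cite{LS}. It shows for example that $\Cr_n(k)$ is not simple when $n\ge 5$ and $k$ is infinite, and when $n=3$ and $k$ is one of various non-closed fields. It does not give this for $n=3$ over an algebraically closed field. As far as we know, that case has remained open in positive characteristic. We treat all fields and all $n\ge 3$ by one argument.\\

{\textbf{\sffamily{Non-simplicity.}}}
Consider the smooth hypersurfaces of degree $>4n$ in $\PP^{n-1}_k$, and let $I$ be the set of their birational classes over $\overline k$. This set is infinite: the Fermat hypersurfaces whose degree is invertible in $k$ have unbounded geometric genus. Put
$$
A=\bigoplus_{I}\Z/2 .
$$

\begin{thm}\label{t-main}
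Let $k$ be a field and $n\ge 3$. There is a surjective homomorphism $\Cr_n(k)\to A$, trivial on $\PGL_{n+1}(k)$, with the following property. If $F\in k[x_1,\dots,x_{n-1}]$ is an affine equation of a smooth hypersurface $\Gamma\subset\PP^{n-1}$ of degree $>4n$, then
$$
(x_1,\dots,x_n)\mapsto (x_1,\dots,x_{n-1},Fx_n)
$$
is sent to the generator indexed by $\Gamma$. In particular, $\Cr_n(k)$ is neither simple nor perfect.
\end{thm}

{\textbf{\sffamily{Free products.}}}
A group is \emph{SQ-universal} if every countable group embeds in one of its quotients.

\begin{thm}\label{t-free}
Let $k$ be a field and $n\ge 3$. There is a surjective homomorphism $\Cr_n(k)\to A*\Z/2$. In particular, $\Cr_n(k)$ is SQ-universal.
\end{thm}

Over subfields of $\mathbb C$, a free product with infinitely many factors is obtained in \cite{BLZ}. We construct only two factors.\\

{\textbf{\sffamily{Generators.}}}
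A \emph{ruling} is a subfield $L$ of $k(x_1,\dots,x_n)$ containing $k$ such that $k(x_1,\dots,x_n)=L(x)$ for some $x$ transcendental over $L$. A Jonqui\`eres transformation is one which preserves the ruling given by the lines through some point. Pan--Simis \cite{PS} asked whether these and the linear transformations generate the Cremona group. For $k\subseteq \mathbb C$ they do not \cite{BLZ}, and the same is true in general.

\begin{thm}\label{t-generators}
Let $k$ be a field and $n\ge 3$. Then $\Cr_n(k)$ has a subgroup of index two which contains $\PGL_{n+1}(k)$ and every transformation that preserves a ruling.
\end{thm}

{\textbf{\sffamily{The method.}}}
Take a conic bundle structure on $\PP^n$, a sufficiently positive divisor $\Gamma$ on its base, and a model on which the fibre over the generic point of $\Gamma$ splits into two lines. The linear systems having the same degree on the two lines form a \emph{wall}. The main point is Proposition \ref{p-rigidity}: a linear system on this wall has strictly larger degree on the fibres of every other conic bundle structure. We prove it by writing down pluricanonical forms. It follows that walls of different conic bundles never meet, and that only finitely many walls separate two given linear systems. Our homomorphisms record the walls between the system of hyperplanes and its transform.

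Several ideas come from earlier work. The shape of the target group, and the idea of counting elementary transformations of conic bundles along complicated divisors modulo $2$, are those of \cite{BLZ}; see also Lamy--Zimmermann \cite{LZ} and Schneider \cite{Schneider} for surfaces over non-closed fields. Reading links and relations from a chamber decomposition is the viewpoint of \cite{HM,Kaloghiros}. Proposition \ref{p-rigidity} is modelled on Sarkisov's rigidity theorem for conic bundles with $4K_S+\Delta$ effective \cite{Sarkisov}, which explains the number $4$. Its proof is an explicit version of Kawamata's positivity for families of pointed rational curves \cite{Kawamata}. None of these results is used as an input.

Walls are defined in Section \ref{s-walls}, the inequality is proved in Section \ref{s-rigidity}, and the homomorphism is constructed in Section \ref{s-crossing}. The three theorems are deduced in Section \ref{s-proofs}.

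\section{Preliminaries}

Up to the end of \ref{c-nonsplit}, the field $k$ is algebraically closed. A \emph{function field} is a finitely generated extension of $k$. We put $K=k(x_1,\dots,x_n)$ and $G=\Aut(K/k)$.

\subsection{Valuations and forms}\label{ss-forms}
Let $F$ be a function field of transcendence degree $r$. A \emph{divisorial valuation} of $F$ is a valuation $u=\ord_E$, where $E$ is a prime divisor on a normal variety with function field $F$. Equivalently, $u$ is trivial on $k$, has value group $\Z$, and has a residue field of transcendence degree $r-1$. Starting from any model on which $u$ has a centre, and blowing up the centre repeatedly, one reaches a model on which the centre is a divisor \cite[Lemma 2.45]{KM}. A \emph{scaled} divisorial valuation is a positive multiple of a divisorial one. This class is stable under extension to a finite overfield and under restriction to a subfield, provided the restriction is non-trivial.

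An \emph{$m$-canonical form} on $F$ is a nonzero element $\eta$ of $(\Omega^r_{F/k})^{\otimes m}$. For a divisorial valuation $u$ and $c>0$ define
$$
\ell_u(\eta)=\ord_u(\eta)+m,\qquad \ell_{cu}(\eta)=c\,\ell_u(\eta).
$$
Thus $\eta$ is regular at $u$ if and only if $\ell_u(\eta)\ge m$. The function $\ell_u$ is additive on tensor products, and $\ell_u(h\eta)=u(h)+\ell_u(\eta)$. A nonzero form $\dlog z_1\wedge\dots\wedge\dlog z_r$ has $\ell_u\ge 0$. Equality holds if $z_1$ is a uniformizer and $z_2,\dots,z_r$ lift a separating transcendence basis of the residue field.

If $F/F_0$ is separable of transcendence degree one, we identify $\Omega^r_{F/k}$ with $\Omega_{F/F_0}\otimes_{F_0}\Omega^{r-1}_{F_0/k}$.

\begin{lem}\label{l-dlog}
Let $F/F_0$ be a separable extension of function fields of transcendence degree one. Let $w$ be a scaled divisorial valuation of $F$ whose restriction $u$ to $F_0$ is non-trivial. Let $\omega$ be an $m$-canonical form on $F_0$, and let $\psi\in F^*$ satisfy $\dlog\psi\neq 0$ in $\Omega_{F/F_0}$. Then for every $\lambda\in F_0^*$,
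$$
\ell_w\big((\dlog\psi)^{m}\otimes\omega\big)\ge \ell_u(\omega)+m\max\{0,w(\lambda\psi-1)\}.
$$
\end{lem}
\begin{proof}
Write $\omega=h(\dlog z_1\wedge\dots\wedge\dlog z_{r-1})^m$ with $u(h)=\ell_u(\omega)$. By \ref{ss-forms}, the left hand side is at least $u(h)$. If $\epsilon=\lambda\psi-1$ has positive value, apply the same bound to $\epsilon$ in place of $\psi$ and use the equality $\dlog\psi=\frac{\epsilon}{1+\epsilon}\dlog\epsilon$ in $\Omega_{F/F_0}$.
\end{proof}

The next lemma takes care of wild ramification. In characteristic zero the two numbers in it are zero.

\begin{lem}\label{l-different}
Let $F/F_0$ be an extension of function fields, let $F_0'/F_0$ be a finite Galois extension linearly disjoint from $F$, and put $F'=FF_0'$. Let $w'$ be a scaled divisorial valuation of $F'$, and assume that its restrictions $w,u',u$ to $F,F_0',F_0$ are non-trivial. Then there are numbers $\delta\le\delta_0$ such that
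$$
\ell_{w'}(\eta)=\ell_w(\eta)+m\delta,\qquad \ell_{u'}(\omega)=\ell_u(\omega)+m\delta_0
$$
for every $m$ and all $m$-canonical forms $\eta$ on $F$ and $\omega$ on $F_0$.
\end{lem}
\begin{proof}
Let $H$ be the common Galois group of $F'/F$ and $F_0'/F_0$. We claim that the first formula holds with
\begin{equation}\label{e-delta}
\delta=\min_{y\in F'^*}\Big(w(\Tr y)-\min_{\sigma\in H}w'(\sigma y)\Big).
\end{equation}
The claim is invariant under scaling, so assume that $w$ has value group $\Z$. Let $J$ be the Jacobson radical of the integral closure of $\OO_w$ in $F'$, let $e$ be the ramification index, and let $J^\nu$ be the different. For a finite separable morphism of smooth varieties, the different at a point of codimension one is generated by the Jacobian determinant \cite[\S 10]{Kunz}. So the formula holds with $\delta=(\nu+1-e)/e$. On the other hand, the ideal $\Tr(J^i)$ has value $\lfloor (i+\nu)/e\rfloor$ by \cite[III, \S 3, Proposition 7]{Serre-LF}. Hence the right hand side of \eqref{e-delta} is
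$$
\min_{i\in\Z}\Big(\Big\lfloor \frac{i+\nu}{e}\Big\rfloor-\frac ie\Big)=\frac{\nu+1-e}{e},
$$
as claimed. In the same way, $\delta_0$ is the minimum of the same expression over the smaller set $F_0'^*$. Therefore $\delta\le\delta_0$.
\end{proof}

\subsection{Conic structures}\label{ss-conic}
A \emph{conic structure} is a subfield $k\subset L\subset K$ such that $K$ is the function field of a smooth conic $C_L$ over $L$. Then $K/L$ is separable and $L$ is algebraically closed in $K$. In particular, no conic structure is properly contained in another one. We say that $L$ is \emph{split} if $C_L$ has an $L$-point, that is, if $L$ is a ruling. The group $G$ permutes the conic structures and preserves the split ones.

The divisorial valuations of $K$ which are trivial on $L$ are the valuations $\ord_P$ for closed points $P\in C_L$. Write an $m$-canonical form on $K$ as $\eta=\Theta\otimes\omega$, where $\Theta\in\Omega_{K/L}^{\otimes m}$ and $\omega$ is a form on $L$. As $C_L$ is smooth over $L$, we have $\ord_P\eta=\ord_P\Theta$. Hence
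\begin{equation}\label{e-degree}
\sum_{P\in C_L}\ord_P(\eta)\deg P=-2m .
\end{equation}

\subsection{Linear systems}\label{ss-systems}
A \emph{system} is a nonzero finite dimensional $k$-subspace $V\subset K$. The product $VV'$ of two systems is the span of the products of their elements. We call $V$ \emph{birational} if the ratios of its elements generate $K$. In that case $VV'$ is birational for every $V'$.

Let $L$ be a conic structure. Let $D_V$ be the smallest divisor on $C_L$ such that
$$
Z_h:=\Div(h)+D_V\ge 0
$$
for all nonzero $h\in V$, and put $d_L(V)=\deg D_V$. We have $D_{VV'}=D_V+D_{V'}$, so $d_L$ is additive on products. It is monotone under inclusion, and $d_L(hV)=d_L(V)$ for $h\in K^*$. Moreover, $d_L(V)\ge0$, with equality exactly when all ratios of elements of $V$ lie in $L$.

Assume that $V$ is birational. Any system $V'$ satisfies $hV'\subseteq V^c$ for some $h\in K^*$ and $c>0$, as one sees by clearing denominators. Thus
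\begin{equation}\label{e-compare}
d_L(V')\le c\,d_L(V)\quad\text{for every conic structure $L$.}
\end{equation}
Also, $V$ maps $C_L\otimes\overline L$ birationally onto its image, and $V$ is Zariski dense in $V\otimes_k\overline L$. So for general $f,g\in V$ the divisor $Z_f+Z_g$ is geometrically reduced, by Bertini's theorem.

\subsection{The tree of a conic}\label{ss-tree}
Let $L$ be a conic structure and $v$ a divisorial valuation of $L$. Denote the completion by $L_v$, its valuation ring by $\widehat\OO_v$, and a uniformizer by $\pi$. Assume that $C_L(L_v)\neq\emptyset$. A \emph{coordinate} is an isomorphism $x\colon C_L\otimes L_v\to\PP^1_{L_v}$.

We recall the Bruhat--Tits tree $T_v$ \cite[II.1]{Serre-Trees}. Its vertices are the classes $[x]$ of coordinates modulo $\PGL_2(\widehat\OO_v)$. A coordinate $x$ defines an oriented edge from $[x]$ to $[x/\pi]$, and the opposite edge is defined by $\pi/x$. Every finite path without backtracking has the form $[x],[x/\pi],\dots,[x/\pi^j]$. An element $\gamma$ of $\PGL_2(L_v)$ moves each vertex by a distance congruent to $v(\det\gamma)$ modulo $2$.

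If the oriented edge $e$ is defined by $x$, put
$$
t_e(P)=\min\{1,\max\{0,v(x(P))\}\}\qquad\text{for } P\in C_L(\overline{L_v}),
$$
where $v(0)=+\infty$ and $v(\infty)=-\infty$. The other coordinates defining $e$ are $(\alpha x+\beta)/(\gamma x+\delta)$ with $\alpha,\delta$ units, $v(\beta)\ge 1$ and $v(\gamma)\ge 0$. So $t_e$ depends only on $e$. The opposite edge gives the function $1-t_e$.

Fix a vertex $o$. The \emph{level} of an edge pointing away from $o$ is the distance from $o$ to its initial vertex. Along a path starting at $o$, the functions $t_e$ are non-increasing. For distinct edges of the same level, the sets $\{t_e>0\}$ are disjoint open discs.

\section{Walls}\label{s-walls}

\subsection{Admissible valuations}\label{ss-admissible}
Let $L$ be a conic structure. A divisorial valuation $v$ of $L$ is \emph{admissible} if
\begin{enumerate}
\item $C_L(L_v)\neq\emptyset$, and
\item for some $m>0$ there are $m$-canonical forms $\omega_0,\dots,\omega_s$ on $L$ which are regular at every divisorial valuation other than $v$, which satisfy $\ord_v\omega_i\ge -m/4$, and such that $L$ is algebraic over $k(\omega_1/\omega_0,\dots,\omega_s/\omega_0)$.
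\end{enumerate}
No model of $L$ appears in the definition, so $G$ acts on the set of admissible pairs $(L,v)$.

\begin{lem}\label{l-admissible}
Let $L$ be a conic structure.

$(1)$ If $S$ is a smooth variety with function field $L$, then all but finitely many admissible valuations of $L$ are given by prime divisors of $S$.

$(2)$ If $L=k(\PP^{n-1})$, then every admissible valuation is given by a hypersurface of degree $\ge 4n$ in $\PP^{n-1}$.

$(3)$ Let $L=k(\PP^{n-1})$, and let $\Gamma\subset\PP^{n-1}$ be an integral hypersurface of degree $>4n$ with multiplicity $\le 4$ at every point. Then $\ord_\Gamma$ satisfies condition $(2)$ of \ref{ss-admissible}.
\end{lem}
\begin{proof}
(1) Let $v$ be admissible, with forms $\omega_i$. We claim that $\ord_E$ restricts to a positive multiple of $v$ for some prime divisor $E\subset\PP^n$. If not, the pullback of $\omega_0$ is a section of $(\Omega^{n-1}_{\PP^n})^{\otimes m}$ which is regular in codimension one, hence everywhere. It is nonzero since $K/L$ is separable. This is impossible, because on any line this bundle is a sum of line bundles of negative degree.

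The map $\PP^n\dashrightarrow S$ is a flat morphism on some dense open set. If $E$ meets this open set, then $v$ is given by a prime divisor of $S$. Only finitely many $E$ do not meet it.

(2) The divisor of $\omega_0$ on $\PP^{n-1}$ has degree $-mn$. So $v$ is given by a hypersurface $\Gamma$, and $-mn\ge-\frac m4\deg\Gamma$.

(3) Take $m=4$ and a basis of the sections of the very ample divisor $4K_{\PP^{n-1}}+\Gamma$. Let $\omega$ be one of these forms and let $u\neq\ord_\Gamma$ be a divisorial valuation. If the centre $Z$ of $u$ is a divisor, then $\omega$ is regular at $u$. Otherwise $Z$ has codimension $c\ge 2$. Shrink around its generic point and blow it up. The order of $\omega$ along the exceptional divisor is at least $4(c-1)-\operatorname{mult}_Z\Gamma\ge 0$. So the poles of $\omega$ are again bounded by the birational transform of $\Gamma$, which has multiplicity $\le\operatorname{mult}_Z\Gamma\le 4$ at all points over the generic point of $Z$. We repeat this until the centre of $u$ is a divisor.
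\end{proof}

\subsection{The balance of a system on an edge}\label{ss-balance}
Let $(L,v)$ be admissible, and let $e$ be the oriented edge of $T_v$ defined by a coordinate $x$. Extend $t_e$ linearly to divisors. For $i=0,1$, let $w_i$ be the Gauss extension of $v$ to $\overline{L_v}(x)$ with $w_i(x)=i$. Checking on constants and on the functions $x-a$, we find
\begin{equation}\label{e-gauss}
t_e(\Div h)=w_1(h)-w_0(h).
\end{equation}
Let $V$ be a system. The valuation $w_i$ takes its minimal value $w_i(V)$ on $V$ outside a proper subspace. Thus for general $h\in V$ the number
$$
\tau_e(V):=t_e(Z_h)=t_e(D_V)+w_1(V)-w_0(V)
$$
does not depend on $h$, and it is additive on products of systems. It lies between $0$ and $d_L(V)$. It is an integer by \eqref{e-gauss}, since $Z_h-d_L(V)\cdot\infty$ is the divisor of a polynomial in $L_v[x]$ and $t_e(\infty)=0$. Define
$$
b_e(V)=2\tau_e(V)-d_L(V)\in\Z .
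$$
Then $b_e$ is additive on products, $b_e(hV)=b_e(V)$ for $h\in K^*$, and $|b_e(V)|\le d_L(V)$. Reversing $e$ changes the sign of $b_e$.

\subsection{Definition of walls}\label{ss-walls}
A \emph{wall} is a triple $(L,v,e)$, where $(L,v)$ is admissible and $e$ is an unoriented edge of $T_v$. We say that it \emph{belongs to} $L$. A birational system $V$ \emph{lies on} the wall if $b_e(V)=0$. A system is \emph{regular} if it is birational and lies on no wall. The wall \emph{separates} two regular systems $V,V'$ if $b_e(V)b_e(V')<0$. All these notions are compatible with the action of $G$.

\begin{lem}\label{l-sink}
Let $L$ be a conic structure, and let $V,V'$ be regular systems.

$(1)$ For each admissible valuation $v$ of $L$ there is a unique vertex $o_v(V)$ of $T_v$ such that $b_e(V)<0$ for every edge $e$ pointing away from $o_v(V)$.

$(2)$ The wall $(L,v,e)$ separates $V,V'$ if and only if $e$ is on the path from $o_v(V)$ to $o_v(V')$.

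$(3)$ We have $o_v(V)=o_v(V')$ for all but finitely many admissible $v$.
\end{lem}
\begin{proof}
Put $d=d_L(V)>0$ and pick $f,g\in V$ such that $Z_f,Z_g$ are disjoint. Fix a vertex $o=[x]$ and write $x=X/Y$. The divisors $Z_h$ are defined by binary forms $F_h(X,Y)$ of degree $d$ which depend $k$-linearly on $h$. After a common rescaling, all these forms have coefficients in $\widehat\OO_v$. Let $N$ be the value of the resultant of $F_f$ and $F_g$.

Let $e$ be an edge of level $j$ pointing away from $o$. After a change of variables in $\GL_2(\widehat\OO_v)$, which does not alter $N$, the edge is defined by $x/\pi^j$. The resultant lies in the ideal generated by $F_f(0,1)$ and $F_g(0,1)$, so $v(F_h(0,1))\le N$ for general $h\in V$. Factoring $F_h$ into linear forms gives
\begin{equation}\label{e-resultant}
(j+1)\tau_e(V)\le\sum_{P\in Z_h}\max\{0,v(x(P))\}\le v(F_h(0,1))\le N .
\end{equation}

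Now consider the edges pointing away from $o$ with $b_e(V)>0$, that is, with $\tau_e(V)>d/2$. Their levels are bounded by \eqref{e-resultant}. By \ref{ss-tree}, there is at most one of each level, and if an edge has this property then so do the edges between it and $o$. So they form a finite path starting at $o$, possibly of length zero. Since $b_e(V)$ is never zero, the endpoint of this path has the property in (1). Uniqueness and (2) follow because reversing an edge changes the sign of $b_e$.

For (3), extend $C_L$ to a smooth conic bundle $\mathcal C\to S$ over a smooth variety with function field $L$. Shrinking $S$, we can assume that the closures $\overline Z_f,\overline Z_g$ are disjoint and finite over $S$, that $\Div(g/f)=\overline Z_g-\overline Z_f$, and that $\Div(h/f)+\overline Z_f\ge 0$ for all nonzero $h\in V$. Let $v$ be admissible and given by a prime divisor of $S$. Then $\mathcal C$ becomes $\PP^1$ over $\widehat\OO_v$, and this defines a vertex $o$ for which we can take $N=0$. So $o_v(V)=o$ by \eqref{e-resultant}. After shrinking $S$ again the same holds for $V'$. We conclude by Lemma \ref{l-admissible} (1).
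\end{proof}

\section{Linear systems on a wall}\label{s-rigidity}

\begin{prop}\label{p-rigidity}
Let $V$ be a birational system lying on a wall $(L,v,e)$. Then
$$
d_{L'}(V)>d_L(V)
$$
for every conic structure $L'\neq L$.
\end{prop}
\begin{proof}
\emph{Step 1.} We construct some pluricanonical forms on $K$. Put $d=d_L(V)>0$ and choose general $f,g\in V$. By \ref{ss-systems}, there is a finite Galois extension $L_1/L$ over which
$$
Z_f=P_1+\dots+P_d,\qquad Z_g=Q_1+\dots+Q_d
$$
with $2d$ distinct rational points. Since $b_e(V)=0$, we have
\begin{equation}\label{e-half}
\sum_i t_e(P_i)=\sum_j t_e(Q_j)=\frac d2
\end{equation}
for both orientations of $e$ and for every $L$-embedding of $L_1$ in $\overline{L_v}$.

Put $K_1=K\otimes_LL_1$, and let $\psi_{ij}\in K_1$ have divisor $P_i-Q_j$ on $C_L\otimes L_1\simeq\PP^1_{L_1}$. The form $\dlog\psi_{ij}\in\Omega_{K_1/L_1}$ depends only on $P_i,Q_j$, and its divisor is $-P_i-Q_j$. So
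$$
\Theta=\bigotimes_{i,j}\dlog\psi_{ij}
$$
is Galois invariant. It is therefore an element of $\Omega_{K/L}^{\otimes d^2}$, with divisor $-d(Z_f+Z_g)$ on $C_L$.

Let $\omega$ be any one of the $m$-canonical forms $\omega_0,\dots,\omega_s$ of \ref{ss-admissible}. Define an $md^2$-canonical form on $K$ by
$$
\eta=\Theta^m\otimes\omega^{d^2}=\bigotimes_{i,j}\big((\dlog\psi_{ij})^m\otimes\omega\big).
$$
We will show that
\begin{equation}\label{e-poles}
\ord_w(\eta)+md\,|w(f/g)|\ge 0
\end{equation}
for every divisorial valuation $w$ of $K$. If $w$ is trivial on $L$, then equality holds, by \ref{ss-conic} and the formula for the divisor of $\Theta$.

\emph{Step 2.} Assume that $w|_L=cu$, where $u$ is a divisorial valuation of $L$ and $c$ is a positive integer. We will prove that $\eta$ is regular at $w$, that is, $\ell_w(\eta)\ge md^2$.

Let $w_1$ be an extension of $w$ to $K_1$, and let $u_1$ be its restriction to $L_1$. Take any $\lambda_{ij}\in L_1^*$ and put
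$$
\gamma_{ij}=\max\{0,w_1(\lambda_{ij}\psi_{ij}-1)\}.
$$
Lemma \ref{l-dlog} gives $\ell_{w_1}(\eta)\ge d^2\ell_{u_1}(\omega)+m\sum\gamma_{ij}$. By Lemma \ref{l-different},
$$
\ell_{w_1}(\eta)=\ell_w(\eta)+md^2\delta,\qquad \ell_{u_1}(\omega)=c\,\ell_u(\omega)+m\delta_0
$$
with $\delta\le\delta_0$. Therefore
\begin{equation}\label{e-estimate}
\ell_w(\eta)\ge cd^2\,\ell_u(\omega)+m\sum_{i,j}\gamma_{ij}.
\end{equation}
If $u\neq v$, then $\ell_u(\omega)\ge m$ and we are done. If $u=v$, then $\ell_u(\omega)\ge 3m/4$, so we are done when $c\ge 2$.

\emph{Step 3.} It remains to treat the case $w|_L=v$. By \eqref{e-estimate}, it is enough to choose the $\lambda_{ij}$ so that $\sum\gamma_{ij}\ge d^2/4$.

We work in the completion of $K_1$ at $w_1$. It contains the completions $K_w$ and $\widehat L_1$ of $K$ and $L_1$, and both of these contain $L_v$. Orient $e$ and let $x$ be a coordinate defining it. Let $\xi\in C_L(K)\subset C_L(K_w)$ be the generic point. It is not an $L_v$-point, as the residue field of $w$ is transcendental over that of $v$. So $x(\xi)\in K_w^*$, and $w(x(\xi))$ is an \emph{integer}. Since $w(\pi)=1$, after replacing $x$ with $\pi/x$ if necessary we can assume that $w(x(\xi))\le 0$.

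Suppose that $t_e(P_i)>0$ and $t_e(Q_j)>0$. Then $x(P_i)$ and $x(Q_j)$ are elements of $\widehat L_1$ of value at least $t_e(P_i)$ and $t_e(Q_j)$ respectively. For some $\mu\in\widehat L_1^*$ we have
$$
\mu\psi_{ij}=\frac{x(\xi)-x(P_i)}{x(\xi)-x(Q_j)}=1+\frac{x(Q_j)-x(P_i)}{x(\xi)-x(Q_j)} .
$$
The denominator has value $\le 0$. Taking $\lambda_{ij}\in L_1^*$ close enough to $\mu$, we get
$$
\gamma_{ij}\ge\min\{t_e(P_i),t_e(Q_j)\}\ge t_e(P_i)\,t_e(Q_j).
$$
For the other pairs $i,j$ this inequality is trivial. Summing and using \eqref{e-half} gives $\sum\gamma_{ij}\ge d^2/4$. This completes the proof of \eqref{e-poles}.

\emph{Step 4.} Let $L'$ be a conic structure with $d_{L'}(V)\le d$. On $C_{L'}$, the divisors of zeros and of poles of $f/g$ each have degree at most $d_{L'}(V)$. So \eqref{e-degree} gives
$$
\sum_{P\in C_{L'}}\big(\ord_P(\eta)+md\,|\ord_P(f/g)|\big)\deg P\le -2md^2+2md\cdot d_{L'}(V)\le 0 .
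$$
By \eqref{e-poles}, every term of the sum is zero. In particular, $\ord_P(\eta)$ does not depend on which of $\omega_0,\dots,\omega_s$ we used. Thus the functions $(\omega_i/\omega_0)^{d^2}$ have neither zeros nor poles on $C_{L'}$, hence they lie in $L'$. But $L$ is algebraic over the field they generate, and $L'$ is algebraically closed in $K$. So $L\subseteq L'$, which forces $L=L'$.
\end{proof}

\subsection{Simplices of systems}\label{ss-simplex}
Let $V_0,\dots,V_r$ be birational systems. We regard them as the vertices of a real simplex, and we extend the functions $d_L$ and $b_e$ to affine functions on it. At a rational point, these functions agree up to a common positive factor with their values on a birational system $\prod V_i^{m_i}$.

The $b_e$ have rational coefficients. So if two of them have a common zero in the simplex, then they have a rational common zero. By Proposition \ref{p-rigidity}, \emph{two walls which meet in the simplex belong to the same conic structure}.

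\section{Crossing walls}\label{s-crossing}

\begin{prop}\label{p-finite}
Only finitely many walls separate two given regular systems $V,V'$.
\end{prop}
\begin{proof}
Fix a conic structure $L_0$. Let $(L,v,e)$ be a separating wall, and put $\alpha=|b_e(V')|$ and $\beta=|b_e(V)|$. The system $W=V^\alpha V'^\beta$ lies on this wall, so $d_L(W)\le d_{L_0}(W)$ by Proposition \ref{p-rigidity}. Hence
$$
\min\{d_L(V),d_L(V')\}\le\max\{d_{L_0}(V),d_{L_0}(V')\}.
$$
By \eqref{e-compare}, both $d_L(V)$ and $d_L(V')$ are then bounded independently of the wall. So are $\alpha$ and $\beta$, which leaves finitely many possibilities for $W$. Now $W$ determines $L$, because $L$ is the only conic structure on which $W$ has minimal degree. Finally, each $L$ contributes finitely many separating walls by Lemma \ref{l-sink}.
\end{proof}

\subsection{The word of a segment}\label{ss-word}
For a $G$-orbit $\mathcal L$ of conic structures, let $\Lambda_{\mathcal L}$ be the $\Z/2$-vector space whose basis is the set of $G$-orbits $[L,v]$ of admissible pairs with $L\in\mathcal L$. Let $\Lambda$ be the free product of all the groups $\Lambda_{\mathcal L}$. The \emph{letter} of a wall $(L,v,e)$ is the element $[L,v]\in\Lambda$. Letters have order two, and the letters of walls belonging to the same conic structure commute.

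Let $V,V'$ be regular systems. Each separating wall meets the segment from $V$ to $V'$ in one point, and the other walls do not meet it. Define $\Phi(V,V')\in\Lambda$ to be the product of the letters of the separating walls, in the order in which they are met. The product is finite by Proposition \ref{p-finite}. Walls met at the same point have commuting letters by \ref{ss-simplex}, so $\Phi(V,V')$ is well defined. Clearly
$$
\Phi(V',V)=\Phi(V,V')^{-1},\qquad \Phi(gV,gV')=\Phi(V,V')\quad\text{for } g\in G .
$$

\begin{lem}\label{l-cocycle}
For regular systems $V,V',V''$ we have
$$
\Phi(V,V')\,\Phi(V',V'')=\Phi(V,V'').
$$
\end{lem}
\begin{proof}
Consider the triangle with vertices $V,V',V''$, and parametrize its boundary by an interval, starting and ending at $V$. We must show that the word read along this interval is trivial.

A wall which meets the triangle separates two of the vertices, so there are finitely many such walls. Each of them cuts the triangle in a chord, whose endpoints have parameters $r<r'$. Choose a wall with $r'-r$ minimal. If another chord has an endpoint in $[r,r']$, then by minimality it does not have both endpoints in the open interval $(r,r')$. So it meets the chosen chord. By \ref{ss-simplex}, the letters of the two walls commute. Hence the two occurrences of the letter of the chosen wall cancel. Discard this wall and argue by induction on the number of chords.
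\end{proof}

\subsection{The homomorphism}\label{ss-hom}
Let $H=\langle 1,x_1,\dots,x_n\rangle$ be the system of hyperplanes, and let $L_i$ be the ruling generated by the $x_j$ with $j\neq i$. We have $d_{L_i}(H)=1$ for each $i$, and $d_L(H)\ge 1$ for every conic structure $L$. So the minimal degree is attained more than once, and $H$ is regular by Proposition \ref{p-rigidity}. Define
$$
\Phi\colon G\to\Lambda,\qquad \Phi(g)=\Phi(H,gH).
$$
This is a homomorphism, since Lemma \ref{l-cocycle} gives
$$
\Phi(gg')=\Phi(H,gH)\,\Phi(gH,gg'H)=\Phi(g)\Phi(g').
$$
If $g\in\PGL_{n+1}(k)$, then $gH=hH$ for some $h\in K^*$, hence $\Phi(g)=1$.

Suppose that $g\in G$ fixes a conic structure $L$ pointwise. It then acts on $C_L$. For each admissible $v$ it gives an element of $\PGL_2(L_v)$, up to conjugacy, so $v(\det g)\in\Z/2$ is defined.

\begin{prop}\label{p-compute}
Let $L$ be a conic structure with orbit $\mathcal L$. There is $c_L\in\Lambda$ with the following properties.

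$(1)$ If $gL=L$, then $c_L^{-1}\Phi(g)c_L\in\Lambda_{\mathcal L}$.

$(2)$ If $g$ fixes $L$ pointwise, then
$$
c_L^{-1}\Phi(g)c_L=\sum_{v\ \mathrm{admissible}}v(\det g)\,[L,v],
$$
where the sum has finitely many nonzero terms.

$(3)$ $c_L$ is a product of letters $[L',v']$ with $d_{L'}(H)<d_L(H)$. In particular, $c_L=1$ if $d_L(H)=1$.
\end{prop}
\begin{proof}
Choose a system $U\subset L$ whose ratios generate $L$. Then $d_L(U)=0$, and $d_{L'}(U)\ge 1$ for every conic structure $L'\neq L$. Put $V=HU^N$ with $N=d_L(H)$. We have
\begin{equation}\label{e-deep}
d_{L'}(V)>d_L(V)\quad\text{for all } L'\neq L .
\end{equation}
By Proposition \ref{p-rigidity}, $V$ lies on no wall belonging to such an $L'$. For the walls belonging to $L$ we have $b_e(U)=0$, so $b_e(V)=b_e(H)\neq0$. Thus $V$ is regular. Put $c_L=\Phi(H,V)$. By Lemma \ref{l-cocycle},
$$
\Phi(g)=\Phi(H,V)\,\Phi(V,gV)\,\Phi(gV,gH)=c_L\,\Phi(V,gV)\,c_L^{-1}.
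$$

Assume that $gL=L$. Then \eqref{e-deep} holds for $gV$ too, hence at every point of the segment from $V$ to $gV$. So only walls belonging to $L$ meet this segment, which proves (1).

Assume that $g$ fixes $L$ pointwise. By Lemma \ref{l-sink}, the number of walls $(L,v,e)$ separating $V$ and $gV$, for a given $v$, is the distance from $o_v(V)$ to $o_v(gV)=g\,o_v(V)$. This is congruent to $v(\det g)$ modulo $2$ by \ref{ss-tree}, which proves (2).

Finally, we saw that no wall belonging to $L$ separates $H$ and $V$. On the segment from $H$ to $V$, the function $d_L$ is constant and $d_{L'}\ge d_{L'}(H)$. So if a wall belonging to $L'\neq L$ meets the segment, Proposition \ref{p-rigidity} gives $d_{L'}(H)<d_L(H)$. This proves (3).
\end{proof}

\section{Proofs of \ref{t-main}, \ref{t-free} and \ref{t-generators}}\label{s-proofs}

The ruling $L_n$ will give the factor $A$. For the other factor we need a conic structure which is not split.

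\begin{constr}\label{c-nonsplit}
Rename the variables $x_1,\dots,x_n$ as $a,b,y,z_2,\dots,z_{n-2}$, and put
$$
z_1=a^2+ab+yb^2,\qquad M=k(y,z_1,\dots,z_{n-2}).
$$
Then $K$ is the function field of the conic $X^2+XY+yY^2=z_1T^2$ over $M$. This conic is smooth in every characteristic. So $M$ is a conic structure, and $d_M(H)=2$. The polynomial $\theta^2-\theta+y$ is irreducible over $k(y,z_2,\dots,z_{n-2})$. Hence $X^2+XY+yY^2$ has finite and even $z_1$-adic value whenever $X,Y\in M$ are not both zero. Therefore $M$ is not split.

\emph{An automorphism.} Choose an integer $r>2n$, divisible by the characteristic if the characteristic is positive, and put
$$
\alpha=y^r+z_1^{r-1}+\dots+z_{n-2}^{r-1},\qquad Q=\alpha^2+\alpha+y .
$$
Let $\theta,\overline\theta$ be the roots of $\theta^2-\theta+y$. The norm of $a+b\theta$ is $z_1$, and the norm of $\alpha+\theta$ is $Q$. Multiplying $a+b\theta$ by $\lambda=(\alpha+\theta)/(\alpha+\overline\theta)$ is an $M$-linear substitution in $a,b$ which preserves $z_1$. It defines an element $\rho\in G$ fixing $M$ pointwise. Both $\rho$ and its inverse are defined over the prime field.

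Over $M(\theta)$, the function $a+b\theta$ is a coordinate on the conic, and $\rho$ multiplies it by $\lambda$. So over any field on which the conic has a point, a matrix representing $\rho$ satisfies
$$
\frac{\operatorname{trace}^2}{\det}=\frac{(1+\lambda)^2}{\lambda}=\frac{(2\alpha+1)^2}{Q}\neq 0 .
$$
Consequently
\begin{equation}\label{e-det}
v(\det\rho)\equiv v(Q)\pmod 2\quad\text{for every admissible valuation $v$ of $M$.}
\end{equation}

\emph{An admissible valuation.} View $M$ as the function field of $\PP^{n-1}$ with affine coordinates $y,z_1,\dots,z_{n-2}$. Let $\Sigma\subset\PP^{n-1}$ be the hypersurface of degree $2r>4n$ with affine equation $Q$. We show that $\ord_\Sigma$ is admissible.

First, $\Sigma$ is integral. Indeed, setting $s=\alpha$ and eliminating $y=-s^2-s$ identifies its affine part with the hypersurface
$$
z_1^{r-1}+R=0,\qquad R=z_2^{r-1}+\dots+z_{n-2}^{r-1}+(-s^2-s)^r-s .
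$$
The polynomial $R$ vanishes to order one at the origin, so it has a simple irreducible factor and Eisenstein's criterion applies. We also see that $s$, hence $y$, is not constant on $\Sigma$. So $-\alpha$ is a simple root of $\theta^2-\theta+y$ in $k(\Sigma)$. By Hensel's lemma, $\theta$ lies in the completion of $M$ at $\ord_\Sigma$. The conic has the point $(-\theta:1:0)$ over this completion.

By Lemma \ref{l-admissible} (3), it remains to check that $\Sigma$ has multiplicity $\le 4$ everywhere. In positive characteristic we have $\partial Q/\partial y=1$, so the affine part is smooth. In characteristic zero, consider an affine point of $\Sigma$. If some $z_i\neq 0$ there, then $Q$ vanishes to order $\le 2$ along the line in the $z_i$-direction. If all $z_i=0$, we restrict $Q$ to the $y$-axis and get the trinomial $y^{2r}+y^r+y$, whose roots have multiplicity $\le 2$.

For the points at infinity, in any characteristic, use the homogeneous equation
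$$
F^2+Fz_0^r+yz_0^{2r-1},\qquad F=y^r+z_0(z_1^{r-1}+\dots+z_{n-2}^{r-1}).
$$
At such a point $z_0=y=0$ and some $z_i\neq 0$. Since $r-1$ is invertible in $k$, the form $F$ has multiplicity one or two there. So $F^2$ has multiplicity $\le 4$, while the other two terms have multiplicity $\ge r>4$. This proves the claim.
\end{constr}

\subsection{Passing to an arbitrary field}\label{ss-any-field}
Now let $k$ be any field. We apply everything above to $\overline k$, and regard $\Cr_n(k)$ as a subgroup of $G=\Cr_n(\overline k)$. Let $\iota$ be the generator of the second factor of $A*\Z/2$.

If $\Gamma\subset\PP^{n-1}_k$ is a smooth hypersurface of degree $>4n$, then it is geometrically integral as $n\ge 3$. So $(L_n,\ord_\Gamma)$ is admissible by Lemma \ref{l-admissible} (3). Define $q\colon\Lambda\to A*\Z/2$ on letters as follows:
\begin{itemize}
\item for $\Gamma$ as above, $[L_n,\ord_\Gamma]$ goes to the generator of $A$ indexed by $\Gamma$;
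\item $[M,\ord_\Sigma]$ goes to $\iota$;
\item every other letter goes to $1$.
\end{itemize}
The first rule is well defined, because the orbit $[L,v]$ determines the residue field of $v$ up to $\overline k$-isomorphism. The conic structures $L_n$ and $M$ lie in different $G$-orbits, since only the first one is split. So $q$ is a homomorphism. Put
$$
\Psi=q\circ\Phi\colon\Cr_n(k)\to A*\Z/2 .
$$
It is trivial on $\PGL_{n+1}(k)$ by \ref{ss-hom}.

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $F$ and $\Gamma$ be as in the statement, and let $g_F\in\Cr_n(k)$ fix $x_1,\dots,x_{n-1}$ and send $x_n$ to $Fx_n$. Then $g_F$ fixes $L_n$ pointwise and has determinant $F$. The divisor of $F$ on $\PP^{n-1}$ involves only $\Gamma$ and the hyperplane at infinity. So by Lemma \ref{l-admissible} (2), the only admissible valuation with $v(F)\neq 0$ is $\ord_\Gamma$. As $d_{L_n}(H)=1$, Proposition \ref{p-compute} gives $\Phi(g_F)=[L_n,\ord_\Gamma]$. Thus $\Psi(g_F)$ is the generator of $A$ indexed by $\Gamma$. The composite of $\Psi$ with the projection $A*\Z/2\to A$ has the required properties.
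\end{proof}

\begin{proof}[Proof of Theorem \ref{t-free}]
We have just seen that the image of $\Psi$ contains $A$. The element $\rho$ of Construction \ref{c-nonsplit} belongs to $\Cr_n(k)$. By Proposition \ref{p-compute} (2), formula \eqref{e-det} and Lemma \ref{l-admissible} (2),
$$
\Phi(\rho)=c_M\,[M,\ord_\Sigma]\,c_M^{-1}.
$$
Since $d_M(H)=2$, the element $c_M$ is a product of letters $[L',v']$ with $d_{L'}(H)=1$. For such an $L'$ the conic $C_{L'}$ carries an effective divisor of degree one, so $L'$ is split. Hence $q(c_M)\in A$. As $\Psi(\rho)=q(c_M)\,\iota\,q(c_M)^{-1}$, the image of $\Psi$ contains $\iota$ as well, and $\Psi$ is surjective.

A free product of two non-trivial groups which are not both of order two is SQ-universal \cite[Theorem V.10.3]{LySch}. So is any group which maps onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-generators}]
Let $\chi\colon\Cr_n(k)\to\Z/2$ be the composite of $\Psi$ with the projection killing $A$. It is surjective, and it is trivial on $\PGL_{n+1}(k)$. Assume that $g$ preserves a ruling. By Proposition \ref{p-compute} (1), $\Phi(g)$ is conjugate to a product of letters of split conic structures. The map $q$ sends these letters into $A$, so $\chi(g)$ is trivial. The kernel of $\chi$ is the required subgroup.
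\end{proof}

\end{document}
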